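\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem*{problem}{Problem}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\wh}{\widehat}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Bohr's sine problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $A$ is a set of $N$ positive integers. We show that $\sum_{a \in A}\sin ax \geq N^{2/3-o(1)}$ for some real $x$. Bourgain constructed sets for which the sum is $O(N^{2/3})$ everywhere, so this determines the exponent in a problem of H.~Bohr. More generally, if a sine polynomial has $N$ terms, all with positive coefficients, then the sum of the coefficients is at most $N^{1/3+o(1)}$ times the maximum of the polynomial.
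\end{abstract}

\maketitle

\section{Introduction}

Suppose that $A$ is a finite set of positive integers. The cosine sum $\sum_{a \in A}\cos ax$ has maximum $|A|$, attained at the origin. The sine sum vanishes there, and there is no obvious point at which it must be large. We write
\begin{equation*}
S(A):=\sup_{x \in \R}\sum_{a \in A}\sin ax
\end{equation*}
and ask how small $S(A)$ can be in terms of $|A|$. The sum is an odd function, so $S(A)$ is also the maximum of its modulus, and Parseval's theorem gives $S(A) \geq \sqrt{|A|/2}$.

The question goes back to Bohr's work \cite{Bohr} on the uniform convergence of Dirichlet series. The best construction is due to Bourgain; see also \cite[Chapter 6]{Kahane}.
\begin{theorem}[\cite{Bourgain}]\label{thm.bourgain}
For every $N$ there is a set $A$ of $N$ positive integers with $S(A)=O(N^{2/3})$.
\end{theorem}
Konyagin \cite{Konyagin} showed that Parseval's bound is not of the right order, by proving that
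\begin{equation*}
S(A)=\Omega\left(\sqrt{N\log N/\log\log N}\right)
\end{equation*}
when $|A|=N$ is large. This is the strongest lower bound known to us, and it leaves the exponent anywhere between $1/2$ and $2/3$. We shall show that Bourgain's exponent is the correct one.
\begin{theorem}\label{thm.sets}
Suppose that $A$ is a set of $N \geq 2$ positive integers. Then
\begin{equation*}
S(A) \geq N^{2/3}\exp(-O(\log^{5/6}N)).
\end{equation*}
\end{theorem}
The proof uses only that the coefficients are positive, and Theorem \ref{thm.sets} is the case $c_a=1$ of the following.
\begin{theorem}\label{thm.main}
Suppose that $A$ is a set of $N \geq 2$ positive integers and $c_a>0$ for all $a \in A$. Then
\begin{equation*}
\sup_{x \in \R}\sum_{a \in A}c_a\sin ax \geq N^{-1/3}\exp(-O(\log^{5/6}N))\sum_{a \in A}c_a.
\end{equation*}
\end{theorem}

Bohr's problem is a companion to Chowla's problem on the minimum of a cosine sum. Polynomial bounds for the latter were recently found by Bedert \cite{Bedert} and by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}; see also \cite{Shankar}. Those bounds lie below $\sqrt{N}$, whereas here $\sqrt{N}$ is the starting point.

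Our strategy has parallels with Sanders' work \cite{Sanders} on Chowla's problem in abelian groups, although we use no result from that paper. Sanders tests a pointwise bound on a Fourier transform against convolutions built from elements of the set, and finds that the set must be nearly closed under addition. Following Green and Konyagin \cite{GK}, he also selects a level of smoothing at which the relevant function is nearly invariant under small translations. Our argument has similar steps, with negation in place of addition. Testing against a random walk with steps in $A \cup -A$ shows that, if the sine sum is small, then positive steps are hard to tell from negative ones. On the other hand, at a suitably chosen time certain smoothed statistics of the walk move very little in one step, and from these we can read off the sign of the step.

Several tools come from elsewhere. The phrase `hard to tell' is made precise by the discrepancy method of communication complexity \cite[Chapter 3]{KN}. The choice of time is a relative of the pinning lemma of Montanari \cite{Montanari} and of Raghavendra and Tan \cite{RT}. To read off the sign we combine the hashing scheme of Charikar, Chen and Farach-Colton \cite{CCF} with the binary search used to compare two integers in \cite{Nisan}.

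The paper is arranged as follows. In \S\ref{sec.elementary} we show that the frequencies of a small sine sum occupy many scales. The random walk is introduced in \S\ref{sec.walk}, and the statistics are constructed in \S\ref{sec.continuity}. In \S\ref{sec.leading}, which is independent of the earlier sections, we show how to extract a sign from them. Theorem \ref{thm.main} is deduced in \S\ref{sec.proof}, and \S\ref{sec.remarks} contains some remarks, including a proof of Theorem \ref{thm.bourgain}.

\section{An elementary estimate}\label{sec.elementary}

Suppose that $A$ and $(c_a)_{a \in A}$ are as in Theorem \ref{thm.main}, normalized so that $\sum_a c_a=1$. Let $\mu$ be the symmetric probability measure on $\Z$ with $\mu(a)=\mu(-a)=c_a/2$ for $a \in A$, and put $\nu(b):=\sgn(b)\mu(b)$. With the convention $\wh{f}(x):=\sum_b f(b)e^{-ibx}$, the quantity to be estimated is
\begin{equation*}
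K:=\|\wh{\nu}\|_\infty=\sup_{x \in \R}\sum_{a \in A}c_a\sin ax.
\end{equation*}
By Parseval's theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn.parseval}
K \geq \|\nu\|_{\ell^2(\Z)} \geq (2N)^{-1/2}.
\end{equation}
We keep this notation throughout. Implied constants are absolute, and $o(1)$ denotes a quantity tending to $0$ as $N \to \infty$, uniformly in everything else.

The next lemma is the only way in which the maximum of the sine sum enters the rest of the argument.
\begin{lemma}\label{lem.rect}
Suppose that $Y,Y' \subset \Z$ are finite. Then
\begin{equation}\label{eqn.rect}
\Big|\sum_{y \in Y}\sum_{y' \in Y'}\nu(y'-y)\Big| \leq K\sqrt{|Y||Y'|}.
\end{equation}
In particular, $\mu(\{b:T \leq |b| \leq 2T\}) \leq 4K$ for every positive integer $T$.
\end{lemma}
\begin{proof}
The sum is $\langle \nu \ast 1_Y,1_{Y'}\rangle$, so (\ref{eqn.rect}) follows from Plancherel's theorem. Now take $Y=\{1-2T,\dots,0\}$ and $Y'=\{1,\dots,2T\}$. Every difference $y'-y$ is positive, and each $b \in [T,2T]$ occurs at least $T$ times. Hence $T\mu([T,2T]) \leq 2TK$, and the result follows since $\mu$ is symmetric.
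\end{proof}
When $K$ is small we may therefore divide almost all of $\mu$ among many widely separated windows. Let $\Lambda$ be the least power of two with $\Lambda \geq N^3$, and put
\begin{equation*}
L:=\left\lfloor \frac{1}{K\log^2N}\right\rfloor.
\end{equation*}
\begin{lemma}\label{lem.windows}
Suppose that $N$ is large and $K \leq N^{-1/3}$. Then $N^{1/4} \leq L \leq N^{1/2}$, and there are powers of two $1=T_0<T_1<\dots<T_L$ such that the disjoint sets
\begin{equation*}
W_j:=\{b \in \Z:\Lambda T_{j-1} \leq |b| \leq T_j/\Lambda\} \qquad (1 \leq j \leq L)
\end{equation*}
satisfy $\mu(W_j)=(1+o(1))/L$.
\end{lemma}
\begin{proof}
The bounds on $L$ follow from the hypothesis and (\ref{eqn.parseval}). Let $T_j$ be the least element of $\{1,2,4,\dots\}$ with $\mu(\{b:|b|<T_j\}) \geq j/L$. By Lemma \ref{lem.rect} this measure is at most $j/L+4K$. Since $4K<1/L$ the $T_j$ are strictly increasing, and
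\begin{equation*}
\mu(\{b:T_{j-1} \leq |b|<T_j\})=1/L+O(K).
\end{equation*}
The part of this set outside $W_j$ is covered by $O(\log N)$ dyadic ranges, so it has measure $O(K\log N)=o(1/L)$.
\end{proof}

\section{Random walks and rectangles}\label{sec.walk}

Suppose that $t>0$. Let $(n_b)_{b \in A \cup -A}$ be independent Poisson variables with means $t\mu(b)$, and put $X_t:=\sum_b n_bb$. Equivalently, $X_t$ is the sum of a Poisson number, with mean $t$, of independent steps with law $\mu$. Its law is
\begin{equation}\label{eqn.law}
\pi_t=e^{-t}\sum_{n=0}^\infty\frac{t^n}{n!}\mu^{(n)},
\end{equation}
where $\mu^{(n)}$ is the $n$-fold convolution of $\mu$. This is symmetric, and it is positive at every point of the group generated by $A$. We write $B$ for one further step with law $\mu$, independent of everything else.

\begin{lemma}\label{lem.poisson}
Suppose that $U$ is an integer-valued random variable independent of $(n_b)_b$, that $\kappa$ is the law of $X_t+U$, and that $\phi:\Z \to \R$. Then
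\begin{equation*}
\sum_{z:\kappa(z)>0}\frac{((\phi\mu)\ast\kappa)(z)^2}{\kappa(z)} \leq \frac{1}{t}\sum_b\phi(b)^2\mu(b)+\Big(\sum_b\phi(b)\mu(b)\Big)^2.
\end{equation*}
\end{lemma}
\begin{proof}
A Poisson variable $n$ with mean $\lambda$ has $\E\, nF(n)=\lambda\E F(n+1)$ for all bounded $F$. Thus $\E\, n_b1_{\{X_t+U=z\}}=t\mu(b)\kappa(z-b)$, and so
\begin{equation}\label{eqn.conditional}
\frac{t((\phi\mu)\ast\kappa)(z)}{\kappa(z)}=\E\Big(\sum_b\phi(b)n_b \Bigm| X_t+U=z\Big).
\end{equation}
Conditional expectation does not increase the second moment, and the second moment of $\sum_b\phi(b)n_b$ is $t\sum_b\phi(b)^2\mu(b)+t^2(\sum_b\phi(b)\mu(b))^2$.
\end{proof}

A \emph{rectangle} in a product $\Omega \times \Omega$ is a set of the form $Y \times Y'$. We say that $\Gamma:\Omega \times \Omega \to \{-1,1\}$ has \emph{complexity at most $M$} if $\Omega \times \Omega$ can be partitioned into at most $M$ rectangles, on each of which $\Gamma$ is constant. The next proposition says that when $K$ is small, a function of low complexity cannot recover the sign of a step from its two endpoints.
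\begin{proposition}\label{prop.discrepancy}
Suppose that $0<t \leq N$ and $\Gamma:\Z \times \Z \to \{-1,1\}$ has complexity at most $M$. Then
\begin{equation*}
|\E\sgn(B)\Gamma(X_t,X_t+B)| \leq \frac{1}{10}+MK\sqrt{\frac{30N}{t}}.
\end{equation*}
\end{proposition}
\begin{proof}
Write $X=X_t$, $\pi=\pi_t$ and $\rho=t/(30N)$. For $b \in A \cup -A$, Lemma \ref{lem.poisson} with $U=0$ and $\phi=1_{\{b\}}$ gives
\begin{equation*}
\E\frac{\pi(X)}{\pi(X+b)}=\sum_{z:\pi(z)>0}\frac{\pi(z-b)^2}{\pi(z)} \leq 1+\frac{1}{t\mu(b)}.
\end{equation*}
Averaging over $b$ with respect to $\mu$, we get $\E(\pi(X)/\pi(X+B)) \leq 1+2N/t \leq 3N/t$. By Markov's inequality,
\begin{equation}\label{eqn.ratio}
\P(\pi(X+B)<\rho\pi(X)) \leq 1/10.
\end{equation}

The expectation in the proposition equals
\begin{equation*}
\sum_{y,y'}\pi(y)\nu(y'-y)\Gamma(y,y').
\end{equation*}
By (\ref{eqn.ratio}), this changes by at most $1/10$ when $\pi(y)$ is replaced by $\omega(y,y'):=\min\{\pi(y),\pi(y')/\rho\}$. Given a rectangle $Y \times Y'$ and $s>0$, consider the finite sets
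\begin{equation*}
Y_s:=\{y \in Y:\pi(y)>s\} \quad\text{and}\quad Y'_s:=\{y' \in Y':\pi(y')>\rho s\}.
\end{equation*}
We have $\int_0^\infty|Y_s|\,ds \leq 1$ and $\int_0^\infty|Y'_s|\,ds \leq 1/\rho$. Hence, by (\ref{eqn.rect}) and the Cauchy--Schwarz inequality,
\begin{align*}
\Big|\sum_{(y,y') \in Y \times Y'}\omega(y,y')\nu(y'-y)\Big| &= \Big|\int_0^\infty\sum_{(y,y') \in Y_s \times Y'_s}\nu(y'-y)\,ds\Big|\\
&\leq K\int_0^\infty\sqrt{|Y_s||Y'_s|}\,ds \leq K\rho^{-1/2}.
\end{align*}
It remains to sum over the rectangles on which $\Gamma$ is constant.
\end{proof}
We shall find a function $\Gamma$ of complexity $N^{o(1)}$ which usually does recover the sign, at a time $t=K^{-1}N^{-o(1)}$. The proposition then gives $K^3 \geq N^{-1-o(1)}$.

\section{Quantitative continuity along the walk}\label{sec.continuity}

Suppose that $r \geq 2$ and $\sigma \in \{-1,1\}$. We call a vector $d \in \R^L$ \emph{$r$-readable with sign $\sigma$} if $\|d\|_2 \leq r$ and there is an index $J$ such that
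\begin{equation*}
\sigma d_J \geq 1 \quad\text{and}\quad |d_j| \leq 1/10 \text{ for all } j>J.
\end{equation*}
In this section $N$ is large, $K \leq N^{-1/3}$, and $T_j$ and $W_j$ are as in Lemma \ref{lem.windows}. We put
\begin{equation*}
R:=\log^{1/6}N \quad\text{and}\quad k:=LN^{-1/R}=L\exp(-\log^{5/6}N),
\end{equation*}
so that $1 \leq k \leq N/2$. Our aim is the following.
\begin{proposition}\label{prop.embedding}
There is a time $t \in [k,2k]$ and a map $u:\Z \to \R^L$ such that, with probability at least $19/20$, the vector $u(X_t+B)-u(X_t)$ is $(2\cdot 10^7R)$-readable with sign $\sgn B$.
\end{proposition}
The $j$th coordinate of $u$ will estimate the number of positive steps minus the number of negative steps which the walk has taken in $W_j$. The estimate is made from the position of the walk blurred at scale $T_{j-1}$. A new step in $W_J$ is then invisible to the coordinates above $J$, and it is visible to the $J$th because the walk has too little entropy to disturb most windows. The difficulty is that it might alter many of the lower coordinates. We prevent this by our choice of $t$.

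Let $U_1,\dots,U_L$ be integer-valued random variables, independent of each other, of the walk and of $B$, with $\P(U_j=z)$ proportional to $\exp(-|z|/T_{j-1})$. Let $\kappa_{j,t}$ be the law of $X_t+U_j$. It is positive everywhere, and
\begin{equation}\label{eqn.smooth}
e^{-|b|/T_{j-1}} \leq \frac{\kappa_{j,t}(z+b)}{\kappa_{j,t}(z)} \leq e^{|b|/T_{j-1}} \quad\text{for all } z,b \in \Z,
\end{equation}
since these inequalities hold for the law of $U_j$ and are preserved by convolution with a positive measure. Put
\begin{equation*}
\nu_j:=\nu 1_{W_j} \quad\text{and}\quad h_{j,t}:=\frac{\nu_j \ast \kappa_{j,t}}{\kappa_{j,t}}.
\end{equation*}
By (\ref{eqn.conditional}), $th_{j,t}$ is the estimate described above.

\begin{lemma}\label{lem.time}
There is some $t \in [k,2k]$ such that
\begin{equation*}
\sum_{j=1}^L\E\big(h_{j,t}(X_t+U_j+B)-h_{j,t}(X_t+U_j)\big)^2 \leq k^{-2}.
\end{equation*}
\end{lemma}
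\begin{proof}
Fix $j$, abbreviate $\kappa=\kappa_{j,t}$, $w=\nu_j \ast \kappa$ and $h=w/\kappa$, and consider
\begin{equation*}
V_j(t):=\sum_z w(z)^2/\kappa(z).
\end{equation*}
Lemma \ref{lem.poisson} with $\phi=1_{W_j}\sgn$ shows that $0 \leq V_j(t) \leq \mu(W_j)/t$.

From (\ref{eqn.law}) we have $\partial_t\kappa=\mu \ast \kappa-\kappa$ and $\partial_tw=\mu \ast w-w$. By (\ref{eqn.smooth}) the function $h$ is bounded uniformly in $z$ and $t$, and by (\ref{eqn.law}) we have $\kappa_{j,t} \leq e^k\kappa_{j,2k}$ for $t \in [k,2k]$. We may therefore differentiate term by term on this interval, and we get
\begin{align*}
V_j'(t) &= \sum_z\big(2h(z)\partial_tw(z)-h(z)^2\partial_t\kappa(z)\big)\\
&= \sum_{z,b}\kappa(z)\mu(b)\big(2h(z+b)h(z)-h(z+b)^2-h(z)^2\big)\\
&= -\E\big(h(X_t+U_j+B)-h(X_t+U_j)\big)^2.
\end{align*}
The integral over $[k,2k]$ of the sum in the lemma is thus at most $\sum_jV_j(k) \leq 1/k$, and the lemma follows by averaging.
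\end{proof}

Fix this $t$ for the rest of the section, and write
\begin{equation*}
X:=X_t, \qquad \kappa_j:=\kappa_{j,t}, \qquad g_j:=th_{j,t}, \qquad p:=t/L,
\end{equation*}
so that $N^{-1/R} \leq p \leq 2N^{-1/R}$. The increments
\begin{equation*}
D_j:=g_j(X+U_j+B)-g_j(X+U_j)
\end{equation*}
then satisfy
\begin{equation}\label{eqn.energy}
\E\sum_{j=1}^LD_j^2 \leq 4.
\end{equation}
Let $\mu_j^+$ and $\mu_j^-$ be the restrictions of $\mu$ to the positive and negative halves of $W_j$. We have $g_j=g_j^+-g_j^-$, where
\begin{equation}\label{eqn.mean}
g_j^\pm:=\frac{t\,\mu_j^\pm \ast \kappa_j}{\kappa_j} \geq 0 \quad\text{and}\quad \E g_j^\pm(X+U_j)=\frac{t\mu(W_j)}{2} \in [p/3,p].
\end{equation}
With probability $1-o(1)$ the step $B$ lies in one of the windows. When it does, we write $J$ for the index of that window.

\begin{lemma}\label{lem.above}
With probability $1-o(1)$, the index $J$ exists and $|D_j| \leq 1/N$ for all $j>J$.
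\end{lemma}
\begin{proof}
If $j>J$ then $|B| \leq T_{j-1}/\Lambda$. The inequalities (\ref{eqn.smooth}) hold for $\mu_j^\pm \ast \kappa_j$ as well as for $\kappa_j$, so
\begin{equation*}
|g_j^\pm(z+B)-g_j^\pm(z)| \leq (e^{2/\Lambda}-1)g_j^\pm(z) \leq 3g_j^\pm(z)/\Lambda
\end{equation*}
for all $z$. By (\ref{eqn.mean}) the sum $\sum_{j>J}|D_j|$, taken to be $0$ when $J$ does not exist, has expectation at most $3t/\Lambda \leq 3N^{-2}$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem.detect}
Put $\eta:=10^{-6}/R$. With probability at least $49/50-o(1)$, the index $J$ exists and $\sgn(B)D_J \geq \eta$.
\end{lemma}
\begin{proof}
We first choose a system of nested partitions of $\Z$. Given an integer $s$, a \emph{$j$-cell} is a set of the form $s+nT_j+\{0,\dots,T_j-1\}$ with $n \in \Z$. If $s$ is uniform on $\{0,\dots,T_L-1\}$ and $1 \leq j \leq L$, then the probability that some integer within $2T_j/\Lambda$ of $X$ lies outside the $j$-cell of $X$ is at most $4/\Lambda$. We may therefore fix $s$ so that the sum over $j$ of these probabilities is at most $4L/\Lambda \leq N^{-2}$.

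We also have $\P(|U_j|>NT_{j-1}) \leq e^{-N}$, and $NT_{j-1} \leq T_j/\Lambda$ because $W_j$ is non-empty. Hence for each $j$ there is an event $\mathcal{G}_j$, depending only on $X$ and $U_j$ and of probability at least $1-2N^{-2}$, on which
\begin{itemize}
\item $|U_j| \leq NT_{j-1}$, and
\item the points $X$, $X+U_j$ and $X+U_j+b$ for $b \in W_j$ all lie in the same $j$-cell.
\end{itemize}

Next we show that $X$ is usually predictable inside its cell. Put $\beta:=400Rp$. For large $N$ we have
\begin{equation*}
2N^{-2} \leq \beta=o(1) \quad\text{and}\quad \log(1/\beta) \geq (\log N)/(2R).
\end{equation*}
Call a $j$-cell $I$ with $\P(X \in I)>0$ \emph{concentrated} if it contains a $(j-1)$-cell $I^*$ with $\P(X \in I^* \mid X \in I) \geq 1-\beta$. Let $\theta_j$ be the probability that the $j$-cell of $X$ is not concentrated.

A probability distribution with no atom of mass at least $1-\beta$ has Shannon entropy at least $\beta\log(1/\beta)$. Indeed, if its largest atom has mass $q \geq 1/2$ then its entropy is at least the binary entropy of $q$, and otherwise its entropy is at least $\log 2$. The chain rule for entropy, applied to our nested partitions, now gives
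\begin{equation*}
\beta\log(1/\beta)\sum_{j=1}^L\theta_j \leq H(X).
\end{equation*}
The number of steps of the walk has mean $t \geq 1$, and hence entropy at most $1+\log(1+t) \leq 2t$. Each step has entropy at most $\log 2N$. Thus $H(X) \leq 2t+t\log 2N \leq 2pL\log N$, and so
\begin{equation}\label{eqn.theta}
\sum_{j=1}^L\theta_j \leq L/100.
\end{equation}

Now fix $j$, and let $E$ be the union, over all concentrated $j$-cells $I$, of the sets
\begin{equation*}
\{z \in I:z>\max I^*+NT_{j-1}\}.
\end{equation*}
Let $a$ be a random variable, independent of $X$ and $U_j$, whose law is proportional to $\mu_j^+$. Write $\kappa^+$ and $\kappa^-$ for the laws of $X+U_j+a$ and $X+U_j-a$, so that
\begin{equation}\label{eqn.likelihood}
g_j^\pm=\frac{t\mu(W_j)}{2}\cdot\frac{\kappa^\pm}{\kappa_j}.
\end{equation}
Suppose that $\mathcal{G}_j$ holds. If $X+U_j$ or $X+U_j-a$ lies in $E$, then $X \in I \setminus I^*$ for some concentrated $I$, and this has probability at most $\beta$. On the other hand, if $X \in I^*$ for some concentrated $I$, then $X+U_j+a \in E$, because $a \geq \Lambda T_{j-1}>(2N+1)T_{j-1}$. Therefore
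\begin{equation*}
\kappa_j(E) \leq 2\beta, \qquad \kappa^-(E) \leq 2\beta \qquad\text{and}\qquad \kappa^+(E) \geq 1-\theta_j-2\beta.
\end{equation*}
It follows that the points of $E$ at which $\kappa^+<\kappa_j/(200\beta)$ have $\kappa^+$-measure at most $1/100$, and those at which $\kappa^+<2\kappa^-$ have $\kappa^+$-measure at most $4\beta$. At every other point $z \in E$, (\ref{eqn.mean}) and (\ref{eqn.likelihood}) give
\begin{equation*}
g_j(z) \geq \frac{g_j^+(z)}{2} \geq \frac{p}{1200\beta} \geq 2\eta.
\end{equation*}
By (\ref{eqn.mean}) we also have $\P(g_j(X+U_j)>\eta) \leq p/\eta=o(1)$. Combining these estimates,
\begin{equation*}
\P(D_j<\eta \mid B \in W_j,\ B>0) \leq \theta_j+1/100+o(1).
\end{equation*}
The function $g_j$ is odd, and $(X,U_j,B)$ has the same law as its negative, so the same bound holds for $\P(-D_j<\eta \mid B \in W_j,\ B<0)$. To finish, sum over $j$ with the weights $\mu(W_j)=(1+o(1))/L$ and use (\ref{eqn.theta}).
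\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.embedding}]
By (\ref{eqn.energy}), the vector $D=(D_j)_j$ has $\|D\|_2 \leq 20$ with probability at least $99/100$. Together with Lemmas \ref{lem.above} and \ref{lem.detect}, this shows that $D/\eta$ is $(20/\eta)$-readable with sign $\sgn B$ with probability at least $97/100-o(1)$. We may therefore fix values of $U_1,\dots,U_L$ for which the conditional probability of this event is at least $19/20$, and take $u(y):=(g_j(y+U_j)/\eta)_{j=1}^L$.
\end{proof}

\section{Reading the leading coordinate}\label{sec.leading}

Suppose that one player knows $v \in \R^L$, another knows $v' \in \R^L$, and $v'-v$ is $r$-readable. Naming the index $J$ would take about $\log_2L$ bits, which is more than we can afford. However, the players can find the sign without ever learning $J$.
\begin{proposition}\label{prop.protocol}
Suppose that $L,r \geq 2$. Then there is a random function $\Gamma:\R^L \times \R^L \to \{-1,1\}$, always of complexity at most
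\begin{equation*}
\exp\big(O(r^4\log^5(r\log_2L))\big),
\end{equation*}
such that $\P(\Gamma(v,v')=\sigma) \geq 19/20$ whenever $v'-v$ is $r$-readable with sign $\sigma$.
\end{proposition}
\begin{proof}
Let $\ell:=\lceil C\log(r\log_2L)\rceil$, where $C$ is a large absolute constant, and let $m:=\lceil 2\cdot 10^6r^4\ell^2\rceil$. We describe a procedure in which the players share some random choices and announce $O(m\ell^3)$ bits in total. Each bit depends only on the speaker's vector, the random choices and the earlier bits. The output $\Gamma(v,v')$ depends only on the random choices and the bits. Once the random choices are fixed, the pairs $(v,v')$ producing a given string of bits form a rectangle, so $\Gamma$ has the stated complexity. In the analysis we assume that $d:=v'-v$ is $r$-readable with sign $\sigma$ and index $J$.

\emph{Buckets.} Assign the indices $1,\dots,L$ independently and uniformly to $m$ buckets. In each non-empty bucket choose an index at which $|d_j|$ is largest, and call it the \emph{leader}; the players do not know which index this is. The sum of $d_j^2d_{j'}^2$ over ordered pairs of distinct indices in a common bucket has expectation at most $r^4/m$. With probability at least $49/50$ it is therefore at most $(200\ell)^{-2}$, and we assume that this is so. A bucket with total squared mass $\tau$ and leader $i$ contributes
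\begin{equation*}
\sum_jd_j^2(\tau-d_j^2) \geq \tau(\tau-d_i^2) \geq (\tau-d_i^2)^2
\end{equation*}
to this sum. Hence in each bucket the indices other than the leader have total squared mass at most $1/(200\ell)$. In particular, $J$ is a leader.

\emph{Queries.} A query is specified by a non-empty bucket, with leader $i$ say, and a set $Z \subset \{1,\dots,L\}$. Fresh independent uniform signs $\epsilon_1,\dots,\epsilon_L$ are drawn. The players form $\alpha=\sum\epsilon_jv_j$ and $\alpha'=\sum\epsilon_jv'_j$, summing over the indices of the bucket which lie in $Z$. They announce $\lfloor 10\alpha\rfloor$ and $\lfloor 10\alpha'\rfloor$ modulo $Q:=\lceil 30r\rceil$, which takes $O(\ell)$ bits. The \emph{answer} is one tenth of the representative of $\lfloor 10\alpha'\rfloor-\lfloor 10\alpha\rfloor$ modulo $Q$ in $(-Q/2,Q/2]$.

By Hoeffding's inequality, the indices other than $i$ contribute at most $1/10$ in modulus to $\alpha'-\alpha$, except with probability at most $2e^{-\ell}$. Outside this exceptional event we have $|\lfloor 10\alpha'\rfloor-\lfloor 10\alpha\rfloor| \leq 10r+2<Q/2$, and so
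\begin{equation}\label{eqn.answer}
|\text{answer}-\epsilon_id_i1_Z(i)| \leq 1/5.
\end{equation}
Assume for now that (\ref{eqn.answer}) holds for every query made.

\emph{Heavy buckets.} Query each non-empty bucket with $Z=\{1,\dots,L\}$, and call it \emph{heavy} if the answer exceeds $3/4$ in modulus. The bucket containing $J$ is heavy. The leader $i$ of any heavy bucket has $|d_i|>1/2$, and hence $i \leq J$. Moreover, for any $Z$, one query decides whether such a leader lies in $Z$: it does precisely when the answer exceeds $1/4$ in modulus.

\emph{Comparing leaders.} Write the indices in binary, all with the same number $O(\log L)$ of digits. To test whether the leaders of two heavy buckets agree in their first $n$ digits, choose a uniformly random set of binary strings of length $n$, and let $Z$ consist of the indices which begin with one of these strings. Decide for each of the two leaders whether it lies in $Z$. Do this $\ell$ times independently, and declare agreement if the leaders are never separated. The test errs with probability at most $2^{-\ell}$.

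A binary search on $n$, using $O(\ell)$ tests, locates the first digit at which the leaders differ. One further query shows which leader has a $1$ in that place. So two leaders can be compared with $O(\ell^2)$ queries. After fewer than $m$ comparisons the players know which heavy bucket has the largest leader, and this leader is $J$.

\emph{The sign.} Query that bucket with $Z=\{1,\dots,L\}$. By (\ref{eqn.answer}) the answer has sign $\epsilon_J\sigma$, where $(\epsilon_j)_j$ are the signs drawn for this query. A last query, with the set $\{j:\epsilon_j=1\}$ and fresh signs, determines $\epsilon_J$ and hence $\sigma$.

On arbitrary inputs the players follow the same rules, and output $1$ if no bucket is heavy. They never make more than $O(m\ell^2)$ queries, so they announce $O(m\ell^3)$ bits. On readable inputs the probability of error is at most
\begin{equation*}
1/50+O(m\ell^22^{-\ell})=1/50+O(r^4\ell^42^{-\ell}),
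\end{equation*}
which is at most $1/20$ if $C$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

In the notation of \S\ref{sec.elementary}, we have to show that $K \geq N^{-1/3}\exp(-O(\log^{5/6}N))$. By (\ref{eqn.parseval}) we may suppose that $N$ is large, and we may certainly assume $K \leq N^{-1/3}$.

Let $t$ and $u$ be given by Proposition \ref{prop.embedding}. Let $\Gamma$ be given by Proposition \ref{prop.protocol} with $r=2\cdot 10^7\log^{1/6}N$, chosen independently of $X_t$ and $B$. Then
\begin{equation*}
\P\big(\Gamma(u(X_t),u(X_t+B))=\sgn B\big) \geq (19/20)^2>9/10,
\end{equation*}
and we fix an outcome of $\Gamma$ for which this probability still exceeds $9/10$. The preimage of a rectangle under $u \times u$ is a rectangle, so $(y,y') \mapsto \Gamma(u(y),u(y'))$ has complexity at most
\begin{equation*}
M=\exp\big(O(\log^{2/3}N(\log\log N)^5)\big) \leq \exp(O(\log^{5/6}N)).
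\end{equation*}
Since $t \leq 2k \leq N$, Proposition \ref{prop.discrepancy} applies to this function and gives
\begin{equation*}
\frac{4}{5} \leq \frac{1}{10}+MK\sqrt{\frac{30N}{t}}.
\end{equation*}
Thus $K^2=\Omega(t/(NM^2))$. Finally,
\begin{equation*}
t \geq k \geq \frac{\exp(-\log^{5/6}N)}{2K\log^2N},
\end{equation*}
so $K^3 \geq N^{-1}\exp(-O(\log^{5/6}N))$, as required. \qed

\section{Concluding remarks}\label{sec.remarks}

Theorem \ref{thm.bourgain} is proved by random selection from the bounded series $\sum_n(\sin nx)/n$. We recall the argument, so that both halves of the estimate
\begin{equation*}
\inf_{|A|=N}S(A)=N^{2/3+o(1)}
\end{equation*}
can be checked here.
\begin{proof}[Proof of Theorem \ref{thm.bourgain}]
Suppose that $N$ is large, and put $T:=\lceil\exp(N^{1/3})\rceil$ and $\lambda:=\sum_{N^2<n \leq T}1/n=(1+o(1))N^{1/3}$. Choose $a_1,\dots,a_N$ independently from $(N^2,T]$, taking the value $n$ with probability $1/(\lambda n)$. They are distinct with probability at least $1-1/\lambda$.

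The partial sums of $\sum_n(\sin nx)/n$ are uniformly bounded, so $\sum_i\sin a_ix$ has mean $O(N/\lambda)=O(N^{2/3})$ for every $x$. By Hoeffding's inequality, it differs from its mean by more than $2N^{2/3}$ with probability at most $2\exp(-2N^{1/3})$. With probability $1-o(1)$ it is therefore $O(N^{2/3})$ at each of $NT$ equally spaced points of $[0,2\pi)$. Its derivative is at most $NT$ in modulus, so it is then $O(N^{2/3})$ everywhere.
\end{proof}

Theorem \ref{thm.main} extends to distinct positive real frequencies. Write these as $\langle m_i,\xi\rangle$, where the $m_i$ are integer vectors and the coordinates of $\xi$ are linearly independent over the rationals. By Kronecker's theorem, the supremum of the sine sum over $\R$ is the supremum of $\sum_ic_i\sin\langle m_i,\theta\rangle$ over all real vectors $\theta$. Now restrict to $\theta=xv$, where $v$ is an integer vector so close in direction to $\xi$ that the integers $\langle m_i,v\rangle$ are positive and distinct.

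We have determined the exponent in Bohr's problem, but not the exact order of magnitude. The factor $\exp(-O(\log^{5/6}N))$ comes from a compromise. A longer walk strengthens Proposition \ref{prop.discrepancy}, but it makes a new step fainter in Lemma \ref{lem.detect}, and so raises the cost of Proposition \ref{prop.protocol}. We have not optimized the power $5/6$, and removing the factor altogether seems to need another idea.
\begin{problem}
Decide whether $S(A)=\Omega(|A|^{2/3})$ for every finite set $A$ of positive integers.
\end{problem}

\end{document}
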